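# On link-homotopy in 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Link-homotopy is the equivalence relation on links generated by crossing changes between strands of the same component. Habegger and Lin gave an algorithm which decides it for links in $S^3$. We show that no such algorithm exists in any compact oriented 3-manifold with infinite fundamental group, not even in the solid torus. In each such manifold there is a link whose Milnor link group has unsolvable word problem, and no computable family of invariants classifies links up to link-homotopy.

## 1. Introduction

A *self-crossing change* is a $C_1$-move on a link which involves two strands of the same component. These moves and isotopies generate *link-homotopy*, introduced by Milnor [Mi].

In $S^3$, links are classified up to link-homotopy by Milnor [Mi] for at most three components, and by Levine [L] for four. Habegger and Lin [HL] gave an algorithm for any number of components (see also [KMi]). For $n$-component Brunnian links, link-homotopy coincides with $C_n$-equivalence. Meilhan and Yasuhara [MY] start from this fact to classify several families of links up to $C_n$-moves by Milnor invariants.

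Milnor set up his theory in an arbitrary orientable 3-manifold. Linking numbers and Milnor invariants have since been extended to various 3-manifolds, see for example [Mil, Sc, St]. For knots, link-homotopy is the conjugacy problem in the fundamental group, which is solvable [P]. It is thus natural to ask whether the Habegger–Lin algorithm extends beyond $S^3$. We prove that it does not.

Denote by $L\sqcup O$ the union of a link $L$ and an unknot lying in a ball disjoint from $L$.

**Theorem 1.1.** *Let $M$ be a compact connected oriented 3-manifold with infinite fundamental group. There is a link $L$ in $M$ such that no algorithm decides, given a knot $K$ in $M\setminus L$, whether $L\cup K$ is link-homotopic to $L\sqcup O$. In particular, link-homotopy in $M$ is undecidable.*

One family of links works for all manifolds. Denote by $G(L)$ Milnor's link group (see §2.1).

**Theorem 1.2.** *There are a link $L$ in the solid torus $W$, a computable sequence of knots $K_n$ in $W\setminus L$ $(n\in\mathbb Z)$, and a recursively enumerable, non-recursive set $\mathcal H\subset\mathbb Z$, with the following property. For any embedding of $W$ in an oriented 3-manifold $M$ such that the core has infinite order in $\pi_1(M)$, the following are equivalent:*

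1. *$n\in\mathcal H$;*
2. *$K_n$ represents the trivial element of $G(L)$;*
3. *$L\cup K_n$ is link-homotopic to $L\sqcup O$ in $M$.*

*All components of $L\cup K_n$ are null-homotopic in $W$.*

In particular $G(L)$ has unsolvable word problem. For links in $S^3$ the link group is finitely generated and nilpotent, so this cannot happen there.

The next consequence rules out a classification of the kind given by Milnor invariants.

**Corollary 1.3.** *Let $M$ be as in Theorem 1.1. Let $\nu_1,\nu_2,\dots$ be link-homotopy invariants of links in $M$ such that an algorithm decides, given $j$ and two links, whether $\nu_j$ takes the same value on them. Then there are two links which are not link-homotopic and which no $\nu_j$ distinguishes.*

We also obtain a statement about classical links: the Habegger–Lin problem becomes undecidable when a single component is not allowed to cross itself.

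**Corollary 1.4.** *Consider links in $S^3$ whose first component is unknotted, up to isotopies and self-crossing changes of the other components. This equivalence relation is undecidable.*

We do not treat nontrivial finite fundamental groups, and we make no attempt to minimize the number of components. We also leave open whether $C_n$-equivalence is undecidable in some 3-manifold.

The proof rests on the fact that, in a link group, a commutator is trivial if it involves the same component twice, however far apart the two occurrences lie in the universal cover. We use this to synchronize two distant commutators, whose positions serve as two counters. The resulting relations resemble those in the cohomology of the deleted product of a graph (compare [A]). The computation which we simulate is due to Conway [C]. Counter machines were used by Kharlampovich [Kh] to obtain solvable groups with unsolvable word problem. Our obstruction is a variant of Milnor's use of the Magnus expansion.

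The rest of the paper is organized as follows. In Section 2 we recall link groups and give two lemmas. In Section 3 we encode Conway's function in a graph. In Section 4 we construct $L$ and $K_n$, and show that $K_n$ is trivial in $G(L)$ for $n\in\mathcal H$. In Section 5 we prove the converse. In Section 6 we deduce the results above.

## 2. Link groups and Brunnian braids

### 2.1. A brief review of link groups

We write $[g,h]=ghg^{-1}h^{-1}$ in a group, and $[X,Y]=XY-YX$ in a ring.

Let $L$ be a link in $M$. For a component $c$, let $A_c$ be the normal closure of a meridian of $c$ in $\pi_1(M\setminus L)$. The *link group* is
$$G(L)=\pi_1(M\setminus L)\Big/\prod_c[A_c,A_c].$$
We still denote by $A_c$ its image in $G(L)$, which is an abelian normal subgroup.

**Proposition 2.1** (Milnor [Mi]). *Let $K$ be a knot in $M\setminus L$. Then $L\cup K$ is link-homotopic to $L\sqcup O$ if and only if $K$ is trivial in $G(L)$.*

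Let us recall the reason. Suppose that two links differ by a self-crossing change. If we make the two meridians at the crossing commute, both fundamental groups become that of the complement of the singular link. So $G(L)$ and the conjugacy class of $K$ are unchanged. Conversely, $\prod_c[A_c,A_c]$ is normally generated by commutators of two meridians of the same component. Such a commutator can be removed from $K$ while the two corresponding strands are made to touch.

### 2.2. Some lemmas

Fix a component $c_0$ of $L$. The group $G(L)$ acts on $A_{c_0}$ by conjugation. Let $\mathcal R$ be the image of $\mathbb Z[G(L)]$ in $\operatorname{End}(A_{c_0})$, so that $(g-1)\cdot y=[g,y]$. Let $I_c$ be the two-sided ideal of $\mathcal R$ generated by the elements $g-1$, $g\in A_c$.

**Lemma 2.2.** *We have $I_{c_0}=0$, and $I_c^2=0$ for every $c$.*

*Proof.* The ideal $I_c$ maps $A_{c_0}$ into $A_c\cap A_{c_0}$. The abelian group $A_c$ acts trivially on this normal subgroup. For $c=c_0$, it acts trivially on all of $A_{c_0}$. ∎

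For $d\ge3$, let $\sigma$ be the pure braid whose first $d-1$ strands are straight, and whose last strand runs along the commutator $[m_1,[m_2,\dots,[m_{d-2},m_{d-1}]\dots]]$ of their meridians. It is Brunnian: deleting any strand makes it trivial.

Regard $\sigma$ as a tangle in the ball $B=D^2\times[0,1]$, with base point at the back. The group $\pi_1(B\setminus\sigma)$ is free on the bottom meridians $m_1,\dots,m_d$, and the top meridians are the $\sigma(m_k)$. Join the two ends of the $k$th strand by an arc running down the front of $\partial B$, and thicken these arcs to disjoint disks $\Delta_k\subset\partial B$. For the trivial braid, each $\partial\Delta_k$ bounds a disk in $B$ which misses the strands.

The *reduced Magnus expansion* sends $m_k$ to $1+X_k$, in the ring of noncommutative polynomials where every monomial with a repeated variable is zero.

**Lemma 2.3.**

1. *Each $\partial\Delta_k$ lies in the normal closure of $m_j$, for every $j$.*
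2. *The expansion of $\sigma(m_k)$ is $(1+\xi_k)(1+X_k)$, where each monomial of $\xi_k$ contains all $d$ variables and starts or ends with $X_k$. Moreover $\sum_k\xi_k=0$.*
3. *For $k<d$, there is a monomial $u_k$, starting with $X_k$ and ending with $X_d$, whose coefficient $\kappa_k$ in $\xi_k$ is $\pm1$. Its coefficient is $-\kappa_k$ in $\xi_d$, and $0$ in all other $\xi_j$.*
4. *Suppose that a representation sends $m_k$ to $\mu_k$ and $\sigma(m_k)$ to $a_k\mu_k$, where the $a_k$ lie in an abelian subgroup $A$ which centralizes all the $\mu_j$. Then it sends loops in $\partial B\setminus\bigcup\Delta_k$ into $A$, and sends $\partial\Delta_k$, suitably oriented, to $a_k$.*

*Proof.* Killing $m_j$ amounts to deleting the $j$th strand, which gives (1).

Write $\sigma(m_k)=\lambda_km_k\lambda_k^{-1}$. Let $1+\Lambda_k$ be the expansion of $\lambda_k$ with $X_k$ set to $0$. Since $\sigma$ is Brunnian, each monomial of $\Lambda_k$ contains all the other variables. So we can take $\xi_k=[\Lambda_k,X_k]$. The relation $\sigma(m_1\cdots m_d)=m_1\cdots m_d$ gives $\sum\xi_k=0$. This proves (2).

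Up to sign, $\Lambda_d$ is an iterated bracket of $X_1,\dots,X_{d-1}$. It thus contains, with coefficient $\pm1$, a monomial starting with any prescribed $X_k$. Multiply this monomial by $X_d$ on the right to obtain $u_k$. By (2), it can only occur in $\xi_k$ and $\xi_d$, with opposite coefficients. This proves (3).

For (4), note that modulo $A$ the representation agrees on $\partial B$ with a representation of the trivial braid. There, all loops in $\partial B\setminus\bigcup\Delta_k$ are trivial. Finally, $\partial\Delta_k$ is the product of the loops around the two punctures of $\Delta_k$, and changing their base paths by elements of $A$ has no effect. ∎

## 3. A graph which iterates a function

### 3.1. Conway's function

**Lemma 3.1** (Conway [C]). *There are integers $P\ge2$, and $r_i>0$, $s_i$ for $0\le i<P$, such that the function*
$$f:\mathbb Z\to\mathbb Z,\qquad f(Px+i)=r_ix+s_i,$$
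*satisfies $f(1)=1$, and such that $\mathcal H=\{n\mid f^k(n)=1\text{ for some }k\ge0\}$ is not recursive.*

*Proof.* Take a register machine with unsolvable halting problem, which clears its registers before halting [Min]. Assign a prime to each register and to each non-halting state, and let $P$ be the product of these primes. Encode a configuration by the prime of its state (or $1$ for the halting state), times the register primes raised to the contents of the registers.

One step multiplies the code $n$ by a positive rational number. This number depends only on $n$ modulo $P$, and its denominator divides $\gcd(n,P)$. For residues which are not divisible by exactly one state prime, take the multiplier $1$. The resulting function has the required form, and the machine halts exactly when the code reaches $1$. ∎

The set $\mathcal H$ is recursively enumerable, and $n\in\mathcal H$ if and only if $f(n)\in\mathcal H$.

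### 3.2. The graph $\Gamma$

Let $N$ be a simplicial triangulation of $S^1\times S^2$. By the *star* of a simplex we mean the union of the tetrahedra meeting it. Take $N$ fine enough to contain edges $\alpha_0,\dots,\alpha_{P-1}$ and triangles $\beta_0,\dots,\beta_{P-1}$ whose $2P$ stars are pairwise disjoint and lie in balls.

We regard a co-oriented triangle as the oriented dual edge joining the two tetrahedra which contain it. Write $\alpha_i=[v_i,w_i]$, oriented from $v_i$. Let $\tau_i,\tau_i'$ be the tetrahedra containing $\beta_i$, and co-orient $\beta_i$ from $\tau_i$ to $\tau_i'$.

Take one copy of $N$ for each $q\in\{*,0,\dots,P-1\}$. Denote by $x^q$ the $q$th copy of a vertex or tetrahedron $x$. For each $i$, identify $x^i$ with $x^*$ when $x$ is

- the vertex $v_i$, or a tetrahedron containing $\alpha_i$;
- the tetrahedron $\tau_i$, or a vertex of $\beta_i$.

The elements so identified are called *double*. Let $V_1$ and $V_2$ be the resulting sets of vertices and tetrahedra.

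We say that $x^q$ and $\tau^q$ are *incident* if $x$ is a vertex of $\tau$. The pairs $\{w_i^i,w_i^*\}$ and $\{(\tau_i')^i,(\tau_i')^*\}$ are called *exceptional*. Note that they are pairwise disjoint.

**Definition.** The graph $\Gamma$ has vertex set $V_1\sqcup V_2$. Two distinct elements are joined by an edge unless they are incident or form an exceptional pair. Two edges of $\Gamma$ are *close* if an end of one is equal or adjacent to an end of the other.

**Lemma 3.2.** *Among any three edges of $\Gamma$, two are close.*

*Proof.* Otherwise the six ends are distinct, and the three edges are the only adjacencies between them. Three of the ends lie in the same $V_j$, and at most one pair of these three is adjacent. So two exceptional pairs have a common element, which is impossible. ∎

An edge $e$ and a triangle $b$ of $N$ give edges $e^q$ and $b^q$ of $\Gamma$ in each copy. The only coincidences are $e^i=e^*$ for $e\subset\beta_i$, and $b^i=b^*$ for $b\supset\alpha_i$.

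We now define an infinite cyclic cover of $\Gamma$. Let $\tilde N$ be the universal cover of $N$, with deck generator $t$, and fix a lift of each of the $2P$ stars. Set
$$\omega_*=(1,-1),\qquad \omega_i=(P,-r_i).$$
For each $q$, choose an integer function $h_q$ on the vertices and tetrahedra of $\tilde N$, as follows.

- The difference $h_q\circ t-h_q$ equals the first coordinate of $\omega_q$ on vertices, and the second on tetrahedra.
- The function $h_*$ vanishes on all the chosen lifts of stars.
- The function $h_i$ vanishes on the chosen lift of the star of $\beta_i$. On that of $\alpha_i$, it equals $-i$ on vertices and $s_i$ on tetrahedra.

The *height* of an oriented edge $e^q$ or $b^q$ is the increment of $h_q$ along a lift. An edge which belongs to two copies gets height $0$ from both. All other edges of $\Gamma$ have height $0$.

Let $\hat\Gamma$ be the graph with vertex set $(V_1\sqcup V_2)\times\mathbb Z$, in which an edge of height $k$ from $x$ to $x'$ lifts to an edge from $(x,n)$ to $(x',n+k)$. We call $n$ the *level* of $(x,n)$.

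For an edge $e$ of $\tilde N$ starting at $x$, let $e^q(m)$ be the corresponding edge of $\hat\Gamma$ starting at $(x^q,m+h_q(x))$. Define $b^q(m)$ likewise. For $q\in\{i,*\}$, let $\hat\alpha_i^q$ and $\hat\beta_i^q$ be the lifts of $\alpha_i^q$ and $\beta_i^q$ which start at level $0$. We call them *test edges*. In the chosen lifts of the stars we have
$$\begin{aligned}
&\hat\alpha_i^i=\alpha_i^i(i),\quad \hat\alpha_i^*=\alpha_i^*(0),\quad b^i(n-s_i)=b^*(n)\ \text{ for } b\supset\alpha_i,\\
&\hat\beta_i^i=\beta_i^i(0),\quad \hat\beta_i^*=\beta_i^*(0),\quad e^i(n)=e^*(n)\ \text{ for } e\subset\beta_i.
\end{aligned}\tag{3.1}$$

A *flag* is a pair $(e,b)$, where $b$ is a co-oriented triangle and $e$ is an edge of its oriented boundary. For a fixed $e$, the triangles $b$ such that $(e,b)$ is a flag form a cycle of dual edges around $e$.

Fix a flag $(e_0,b_0)$ of $\tilde N$ whose projection is disjoint from all the $\alpha_i$ and $\beta_i$. Set
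$$\varepsilon_n=e_0^*(n),\qquad \delta_0=b_0^*(0).$$

### 3.3. Pairings

A *pairing* is a function $\langle\varepsilon,\delta\rangle$ of two oriented edges of $\hat\Gamma$, with values in an abelian group, satisfying the following conditions.

- **(P1)** It changes sign when either edge is reversed.
- **(P2)** In each variable, its sum over the edges issuing from a vertex is zero.
- **(P3)** It vanishes when the images of $\varepsilon$ and $\delta$ in $\Gamma$ are close.
- **(P4)** $\sum_i\big(\langle\hat\alpha_i^i,\delta\rangle-\langle\hat\alpha_i^*,\delta\rangle\big)=0$ and $\sum_i\big(\langle\varepsilon,\hat\beta_i^i\rangle-\langle\varepsilon,\hat\beta_i^*\rangle\big)=0$.

**Proposition 3.3.** *For any pairing and any $n\in\mathcal H$, we have $\langle\varepsilon_n,\delta_0\rangle=\langle\varepsilon_1,\delta_0\rangle$.*

*Proof.* Since exceptional pairs are disjoint, (P3) has the following consequence.

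> $(\dagger)$ Suppose that $\langle\varepsilon,\delta\rangle\neq0$, and that both ends of one of the two edges lie in the same $V_j$. Then each end of the other edge is incident with both of them.

Fix $q,m,m'$. We first show that $\langle e^q(m),b^q(m')\rangle$ does not depend on the flag $(e,b)$ of $\tilde N$. An edge of $\Gamma$ has exactly one lift issuing from a given lift of its initial vertex, so we omit levels from the notation.

*Step 1: changing $e$, with $b$ fixed.* Apply (P2) in the first variable at a vertex $x^q$ of $b$.

Suppose that some end of $b^q$ is not double. By $(\dagger)$, only the two edges of $b$ at $x$ contribute, so they give the same value.

Otherwise $b=[v_i,w_i,u]$ and $q\in\{i,*\}$, and we only use $x=w_i$ and $x=u$. The elements incident with both ends of $b^q$ are $v_i^i=v_i^*$, $w_i^i$, $w_i^*$, $u^i$ and $u^*$. Since $\{w_i^i,w_i^*\}$ is exceptional, any additional edge $\varepsilon$ joins non-double elements of different copies, at least one of which is a copy of $u$. An element of $V_2$ incident with both ends of $\varepsilon$ is then a double tetrahedron containing $u$, that is, an end of $b^q$. So (P2) in the second variable, at an end of $b^q$, reduces to $\langle\varepsilon,b^q\rangle=0$.

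In both cases, the three edges of $b$ give the same value.

*Step 2: changing $b$, with $e$ fixed.* Apply (P2) in the second variable at $\tau^q$, where $\tau\supset e$. If $e\subset\beta_i$ and $q\in\{i,*\}$, we do not use $\tau=\tau_i$.

By $(\dagger)$, a contributing edge $\delta$ joins $\tau^q$ to a copy of a tetrahedron $\tau''\supset e$. We claim that $\langle e^q,\delta\rangle=0$ unless $\delta$ is one of the two dual edges around $e$ in the $q$th copy. By (P2) and $(\dagger)$, it suffices to find an end of $e^q$ at which $e^q$ is the only edge leading to an element incident with both ends of $\delta$. There are two cases.

- The other end of $\delta$ is $(\tau'')^q$, and $\tau\cap\tau''=e$. If some end of $\delta$ is not double, only the ends of $e^q$ are incident with both ends of $\delta$. If both ends of $\delta$ are double, then $e=\alpha_i$ for some $i$. The elements incident with both are then $v_i^q$, $w_i^i$ and $w_i^*$. We use the end $w_i^q$, since $\{w_i^i,w_i^*\}$ is not an edge.
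- The other end of $\delta$ does not lie in the $q$th copy. Then both ends of $e^q$ are double, so $e\subset\beta_i$ for some $i$. The ends of $\delta$ are non-double elements of the copies $i$ and $*$. An element incident with both is thus a double vertex, hence a vertex of $\beta_i$. It cannot be the vertex opposite to $e$, since the ends of $\delta$ would then be $(\tau_i')^i$ and $(\tau_i')^*$, an exceptional pair.

This proves the claim. So consecutive dual edges around $e$ give the same value, except possibly at the one tetrahedron which we did not use. Since these edges form a cycle, they all give the same value.

*Step 3.* Any two flags of $\tilde N$ are related by the changes of Steps 1 and 2, and by reversing both orientations. So we may write
$$[q;m,m']=\langle e^q(m),b^q(m')\rangle .$$
Replacing a flag by its image under $t$ shows that this is invariant under adding $\omega_q$ to $(m,m')$. In particular $[*;m,m']$ depends only on $m+m'$. We denote it by $[m+m']$.

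Apply the first relation of (P4) to $\delta=b^*(y)$, with $b\supset\alpha_i$. By (P3), only the $i$th term of the sum survives. Apply the second relation likewise to $\varepsilon=e^*(y)$, with $e\subset\beta_i$. By (3.1) we obtain, for all $y\in\mathbb Z$,
$$[i;i,y-s_i]=[y],\qquad [i;y,0]=[y].$$
Hence
$$[Px+i]=[i;Px+i,0]=[i;i,r_ix]=[r_ix+s_i].$$
So $[n]=[f(n)]$ for all $n$. Since $[n]=\langle\varepsilon_n,\delta_0\rangle$, the result follows. ∎

For the converse we need one particular pairing.

**Proposition 3.4.** *There is an integer function $\zeta(\varepsilon,\delta)$ satisfying (P1) and the following conditions.*

1. *For each $\delta$, the 1-chain $\zeta(\cdot,\delta)$ is a locally finite sum of finite cycles of $\hat\Gamma$. The same holds for $\zeta(\varepsilon,\cdot)$.*
2. *If $\zeta(\varepsilon,\delta)\ne0$, then the ends of $\varepsilon$ lie over $V_1$, those of $\delta$ lie over $V_2$, and the images of $\varepsilon$ and $\delta$ are not close.*
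3. *$\zeta(\hat\alpha_i^i,\cdot)=\zeta(\hat\alpha_i^*,\cdot)$ and $\zeta(\cdot,\hat\beta_i^i)=\zeta(\cdot,\hat\beta_i^*)$ for each $i$.*
4. *$\zeta(\varepsilon_n,\delta_0)=\mathbf 1_{\mathcal H}(n)$.*

*Proof.* Define $\chi(q;m,m')$, invariant under adding $\omega_q$ to $(m,m')$, by
$$\chi(*;m,m')=\mathbf 1_{\mathcal H}(m+m'),\qquad \chi(i;y,0)=\chi(i;i,y-s_i)=\mathbf 1_{\mathcal H}(y),$$
and by $\chi=0$ on all remaining orbits.

This is consistent. Indeed, an orbit of $\omega_i$ contains at most one point with $m'=0$, and at most one with $m=i$. If it contains both, they are $(Px+i,0)$ and $(i,r_ix)$. The two prescribed values are then $\mathbf 1_{\mathcal H}(Px+i)$ and $\mathbf 1_{\mathcal H}(f(Px+i))$, which agree.

Let $\zeta(\varepsilon,\delta)$ be the coefficient of $\varepsilon\otimes\delta$ in
$$\sum_{q,m,m'}\ \sum_{(e,b)}\chi(q;m,m')\;e^q(m)\otimes b^q(m').$$
Here a reversed edge counts as the negative of the edge, and $(e,b)$ runs over the flags of $\tilde N$ modulo $t$ and modulo reversal of both orientations. By the invariance of $\chi$, the sum does not depend on the representatives.

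Grouping the terms by $b$ gives boundaries of triangles in the first variable. Grouping them by $e$ gives dual cycles in the second. This proves (1). Properties (2) and (4) hold by construction, and (3) follows from (3.1). ∎

## 4. The link $L$ and the knots $K_n$

### 4.1. The construction

Fix a ball $B_0$ in the solid torus $W$. For each vertex $x$ of $\Gamma$, choose a small ball $B_x\subset B_0$. For each edge of height $k$, join the two corresponding balls by a thin tube which winds $k$ times around $W$. We take the tubes of height $0$ inside $B_0$. Let $\Theta$ be the union of these disjoint balls and tubes.

In $B_x$, place the braid $\sigma$ of §2.2, with one strand for each edge at $x$. The tubes are attached along the disks $\Delta_k$. The edge corresponding to the last strand is the *reference edge* at $x$. We choose it to be none of the $\alpha_i^q$ and $\beta_i^q$.

In each tube, place two parallel arcs which join the top end of each of the two strands to the bottom end of the other. This gives one null-homotopic component for each edge of $\Gamma$.

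We add three unknots $J_0,J_1,J_2$ in $B_0\setminus\Theta$, which bound disjoint small disks $D_0,D_1,D_2$.

- The disk $D_0$ is disjoint from $\Theta$.
- The disk $D_1$ is crossed once positively by each tube $\alpha_i^i$, once negatively by each tube $\alpha_i^*$, and meets nothing else.
- The disk $D_2$ is crossed in the same way by the tubes $\beta_i^i$ and $\beta_i^*$.

Let $L$ be the resulting link.

Now embed $W$ in $M$ as in Theorem 1.2. Let $\tilde M$ be the universal cover of $M$, and fix a lift $\tilde B_0$ of $B_0$. Let $\tilde\Theta$ be the preimage of $\Theta$. Since the core has infinite order, the lift of $W$ containing $\tilde B_0$ is its infinite cyclic cover. The part $\hat\Theta$ of $\tilde\Theta$ lying in this lift is a thickening of $\hat\Gamma$, whose vertices of level $0$ lie in $\tilde B_0$.

Let $\Pi$ be the fundamental group of the complement in $\tilde M$ of the preimage of $\Theta\cup J_0\cup J_1\cup J_2$, based in $\tilde B_0$. It maps to $G(L)$. Let $y_j\in\Pi$ be a meridian of the lift $\hat J_j\subset\tilde B_0$ of $J_j$. For $u,u'\in\Pi$, set
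$$\langle u,u'\rangle=\Big[[y_2,u'],\big[[y_1,u],y_0\big]\Big]\in A_{J_0}\subset G(L).$$

For an oriented edge $\varepsilon$ of $\hat\Gamma$, let $\ell_\varepsilon\in\Pi$ be a loop going once around the corresponding tube. Let $K_n$ be a knot in $W\setminus L$ representing the iterated commutator expression
$$\gamma_n=\langle \ell_{\varepsilon_n},\ell_{\delta_0}\rangle\,\langle \ell_{\varepsilon_1},\ell_{\delta_0}\rangle^{-1}.$$
We may take $\ell_{\varepsilon_n}=a^n\ell_{\varepsilon_0}a^{-n}$, for a fixed loop $a$ going once around $W$. So $\gamma_n$ is an explicit word in finitely many fixed loops, and $K_n$ can be computed from $n$. It is null-homotopic in $W$.

### 4.2. The case $n\in\mathcal H$

**Lemma 4.1.** *The map $(u,u')\mapsto\langle u,u'\rangle$ induces a bilinear map on $H_1(\tilde M\setminus\tilde\Theta)$. The function $\langle\varepsilon,\delta\rangle=\langle \ell_\varepsilon,\ell_\delta\rangle$ is a pairing.*

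*Proof.* We use the ring $\mathcal R$ of Lemma 2.2, with $c_0=J_0$.

Let $\ell$ be a loop around a tube of $\tilde\Theta$, lying over an edge with ends $x,x'$. By Lemma 2.3(1), we have $\ell-1\in I_c$ for every component $c$ which enters $B_x$ or $B_{x'}$. If two edges are close, some component enters a ball at an end of each. So for loops $\ell,\ell'$ around their tubes, Lemma 2.2 gives
$$(\ell-1)\,\mathcal R\,(\ell'-1)=0.\tag{4.1}$$
Let $\mathcal I$ be the ideal generated by all the elements $\ell-1$. By (4.1) and Lemma 3.2, we have $\mathcal I^3=0$.

Since $\tilde M$ is simply connected, $\Pi$ is normally generated by loops around tubes and by meridians of lifts of the $J_j$. So $u-1\in\mathcal I+I_{J_1}+I_{J_2}$ for all $u\in\Pi$. Consequently:

> $(\ddagger)$ A product vanishes if it has a factor in $I_{J_1}$, a factor in $I_{J_2}$, and three further factors of the form $u-1$ with $u\in\Pi$.

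In $\mathcal R$, the group commutator satisfies $[y_j,u]-1=[y_j-1,u-1]\,y_j^{-1}u^{-1}$. By $(\ddagger)$ we may drop the factors $y_j^{-1}u^{-1}$, and we obtain
$$\langle u,u'\rangle=[y_2-1,\,u'-1]\;[y_1-1,\,u-1]\cdot y_0 .\tag{4.2}$$
By $(\ddagger)$ again, this expression is a homomorphism in each of $u$ and $u'$. By Lemma 2.2, it vanishes if $u$ or $u'$ is a meridian of a lift of some $J_j$. So it induces a bilinear map on $H_1(\tilde M\setminus\tilde\Theta)$.

Conditions (P1) and (P2) are relations in this homology group. Condition (P3) follows from (4.1) and (4.2).

Finally, a longitude $\lambda$ of $\hat J_1$, based like $y_1$, commutes with $y_1$. So $\langle\lambda,\cdot\rangle=0$. The class of $\lambda$ in $H_1(\tilde M\setminus\tilde\Theta)$ is $\pm\sum_i(\ell_{\hat\alpha_i^i}-\ell_{\hat\alpha_i^*})$. This gives the first relation of (P4), and $\hat J_2$ gives the second. ∎

Combining Lemma 4.1 with Proposition 3.3, we obtain the following.

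**Proposition 4.2.** *If $n\in\mathcal H$, then $\gamma_n=1$ in $G(L)$.*

## 5. A Magnus expansion for the lifted link

In this section we prove the converse.

**Proposition 5.1.** *If $n\notin\mathcal H$, then $\gamma_n\neq1$ in $G(L)$.*

We will construct a representation of the fundamental group of the complement of the preimage of $L$ in $\tilde M$, and evaluate it on $\gamma_n$.

### 5.1. The algebra $\mathcal A$

Take a variable $X_\varepsilon$ for each unoriented edge of $\hat\Gamma$, and three more variables $Y_0,Y_1,Y_2$. The *color* of $X_\varepsilon$ is the component of $L$ over which $\varepsilon$ lies. The color of $Y_j$ is $J_j$.

Let $\varepsilon$ be an oriented edge issuing from a vertex $\hat x$. Lemma 2.3, applied to the variables of the edges at $\hat x$, gives a polynomial $\xi_\varepsilon$. If $\varepsilon$ is not the reference edge, it also gives a monomial $u_\varepsilon$ and a sign $\kappa_\varepsilon$.

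Define a linear form $\varphi$ on the free ring in all the variables by
$$\varphi(Y_1\,u_\varepsilon\,Y_0\,Y_2\,u_\delta)=\kappa_\varepsilon\kappa_\delta\,\zeta(\varepsilon,\delta),$$
and by $\varphi=0$ on all other monomials. Let $\mathcal A$ be the quotient of the free ring by the largest two-sided ideal contained in $\ker\varphi$. Thus $w=0$ in $\mathcal A$ if and only if $\varphi(w'ww'')=0$ for all monomials $w',w''$.

In particular, a monomial is zero in $\mathcal A$ unless it is a subword, in consecutive letters, of a monomial in the support of $\varphi$. By Proposition 3.4(2), any monomial with a repeated color is zero.

Lemma 2.3(3) and Proposition 3.4(1) give
$$\varphi(Y_1\,\xi_\varepsilon\,Y_0\,Y_2\,\xi_\delta)=\zeta(\varepsilon,\delta)\tag{5.1}$$
for all $\varepsilon$ and $\delta$, including reference edges. They also show that a finite sum $\sum c_\varepsilon\xi_\varepsilon$ is zero in $\mathcal A$ as soon as
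$$\sum_\varepsilon c_\varepsilon\zeta(\varepsilon,\delta)=\sum_\varepsilon c_\varepsilon\zeta(\delta,\varepsilon)=0\quad\text{for all }\delta.\tag{5.2}$$
Denoting by $\bar\varepsilon$ the reversed edge, we deduce that in $\mathcal A$
$$\xi_{\bar\varepsilon}=-\xi_\varepsilon,\qquad \xi_{\hat\alpha_i^i}=\xi_{\hat\alpha_i^*},\qquad \xi_{\hat\beta_i^i}=\xi_{\hat\beta_i^*}.\tag{5.3}$$

Let $\mathfrak a\subset\mathcal A$ be spanned by the monomials formed of all the variables at one vertex of $\hat\Gamma$, each used once, with possibly one $Y_1$ or $Y_2$ inserted.

A nonzero monomial without $Y_0$ involves edge variables at a single vertex only. So $\mathfrak a$ annihilates, on both sides, any monomial which contains an edge variable and no $Y_0$. It follows that $A=1+\mathfrak a$ is an abelian group, isomorphic to $\mathfrak a$. It centralizes each $1+X_\varepsilon$, and it is normalized by $1+Y_1$ and $1+Y_2$. It also centralizes the conjugates of $1+X_\varepsilon$ by these two elements.

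The following lemma will allow the test edges to pass through the disks $D_1$ and $D_2$.

**Lemma 5.2.** *Let $\varepsilon_+=\hat\alpha_i^i$, $\varepsilon_-=\hat\alpha_i^*$ and $Y=Y_1$, or else $\varepsilon_+=\hat\beta_i^i$, $\varepsilon_-=\hat\beta_i^*$ and $Y=Y_2$. Let $\eta$ be an edge issuing from the common initial vertex of $\varepsilon_\pm$. Let $\xi'_\eta$ be obtained from $\xi_\eta$ by substituting $X_{\varepsilon_\pm}\pm[Y,X_{\varepsilon_\pm}]$ for $X_{\varepsilon_\pm}$. Then in $\mathcal A$*
$$\xi'_{\varepsilon_\pm}=\xi_{\varepsilon_\pm}\pm[Y,\xi_{\varepsilon_\pm}],\qquad \xi'_\eta=\xi_\eta\quad\text{for }\eta\ne\varepsilon_\pm.$$
*The same holds with $Y$ replaced by $-Y$.*

*Proof.* A monomial formed of $Y$ and of all the variables at this vertex is zero unless it is of the form $Yu_\varepsilon$. So only substitutions in the first letter contribute, and only for the monomials $u_{\varepsilon_\pm}$.

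By Lemma 2.3(3), this gives $\xi'_\eta=\xi_\eta$ if $\eta$ is neither $\varepsilon_\pm$ nor the reference edge. It also gives
$$\xi'_{\varepsilon_\pm}-\xi_{\varepsilon_\pm}=\pm\kappa_{\varepsilon_\pm}Yu_{\varepsilon_\pm}=\pm[Y,\xi_{\varepsilon_\pm}].$$
For the reference edge, use $\sum_\eta\xi'_\eta=\sum_\eta\xi_\eta=0$ and (5.3). ∎

### 5.2. The representation

Let $\hat L\subset\tilde M$ consist of the lifted components which lie in $\hat\Theta$, together with $\hat J_0,\hat J_1,\hat J_2$.

**Lemma 5.3.** *There is a homomorphism $\psi:\pi_1(\tilde M\setminus\hat L)\to\mathcal A^\times$ with the following properties.*

1. *A meridian of the component corresponding to $\varepsilon$ is sent to a conjugate of $1+X_\varepsilon$.*
2. *For suitable base paths, $\psi(y_0)=1+Y_0$, and $\psi(y_j)$ is conjugate to $1+Y_j$ by an element of $A$ for $j=1,2$.*
3. *If $\varepsilon$ is not a test edge, then $\psi(\ell_\varepsilon)=1+\xi_\varepsilon$ for a suitable base path.*

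*Proof.* The unknot $\hat J_0$ is split from the other components. It contributes a free factor, whose generator we send to $1+Y_0$. We ignore it from now on.

Let $B_1,B_2$ be small balls around the lifts of $D_1,D_2$ in $\tilde B_0$, and set $H=\hat\Theta\cup B_1\cup B_2$. This is a thickening of the graph obtained from $\hat\Gamma$ by routing the test edges through two new vertices. We obtain $\psi$ as the holonomy of a flat bundle, glued from pieces.

*The tubes and the balls $B_{\hat x}$.* Orient each edge $\varepsilon$ of $\hat\Gamma$, the test edges being oriented as in §3.2. On a cross-section of its tube, assign to the two strands the meridians
$$p_\varepsilon=1+X_\varepsilon\quad\text{and}\quad(1+\xi_\varepsilon)\,p_\varepsilon .$$
The first is the bottom meridian in the initial ball, and the second is the bottom meridian in the terminal ball.

For a test edge, we make this assignment only beyond $B_j$. On the segment between the initial ball and $B_j$, we conjugate both meridians by $(1+Y_j)^{\pm1}$, according to the sign of the crossing with the disk. This replaces $X_\varepsilon$ by $X_\varepsilon\pm[Y_j,X_\varepsilon]$, and $\xi_\varepsilon$ by $\xi_\varepsilon\pm[Y_j,\xi_\varepsilon]$.

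The complement of the braid in a ball $B_{\hat x}$ has free fundamental group, so the bottom meridians define a representation of it. We must check that the top meridians are the prescribed ones. They are computed by Lemma 2.3(2), since monomials with a repeated color vanish. Multiplying a bottom meridian by an element of $A$ does not change the polynomials $\xi$, by the annihilation property of $\mathfrak a$.

So the top meridian is $(1+\xi_\varepsilon)p_\varepsilon$ in the initial ball. In the terminal ball it is $(1+\xi_{\bar\varepsilon})(1+\xi_\varepsilon)p_\varepsilon$, which equals $p_\varepsilon$ by (5.3). At the initial ball of a pair of test edges, the required equalities are those of Lemma 5.2. By Lemma 2.3(4), the holonomy on $\partial B_{\hat x}$, away from the attaching disks, lies in $A$.

*The balls $B_1$ and $B_2$.* Send the meridian of $\hat J_j$ to $1+Y_j$. The Wirtinger relations for the strands passing through the disk hold by construction. The remaining relation says that the meridian of $\hat J_j$ commutes with its longitude. For $j=1$, this longitude is sent to $1\pm\sum_i(\xi_{\hat\alpha_i^i}-\xi_{\hat\alpha_i^*})$, which equals $1$ by (5.3). The case $j=2$ is the same. Again the holonomy on $\partial B_j$, away from the attaching disks, lies in $A$.

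We thus have a flat bundle on $H\setminus\hat L$, whose structure group reduces to $A$ on $\partial H$. The group $A$ centralizes the holonomy of every cross-section of a tube. So we may reglue the bundle across each tube by any element of $A$. This changes its class in $H^1(\partial H;A)$ by an arbitrary class coming from $H^1(H;A)$, that is, by any class which vanishes on the loops around the tubes.

*The exterior of $H$.* It now suffices to find a homomorphism $H_1(\tilde M\setminus H)\to\mathfrak a$ which takes the prescribed values on the loops around the tubes. Since $H_1(\tilde M)=0$, this group is generated by these loops. The relations are those at the vertices, which already hold, and one relation for each closed oriented surface $\Sigma\subset\tilde M$. This last relation says that the prescribed values, summed with signs over the intersections of $\Sigma$ with the tubes, give zero.

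The terms of this sum which contain no $Y_j$ add up to
$$\sum_\varepsilon(\Sigma\cdot\varepsilon)\,\xi_\varepsilon,$$
where $\varepsilon$ runs over the edges of $\hat\Gamma$ with their chosen orientations. Every closed loop in $\tilde M$ has zero intersection number with $\Sigma$. So by Proposition 3.4(1), the coefficients $\Sigma\cdot\varepsilon$ satisfy (5.2), and this sum is zero.

The other terms come from the initial segments of the test edges. By (5.3), the two segments of a pair $\varepsilon_\pm$ carry opposite terms $\pm[Y_j,\xi_{\varepsilon_+}]$. These two segments form a closed loop through $B_j$, so their contributions cancel.

The required homomorphism therefore exists. After regluing, the two flat bundles agree on $\partial H$, and they define $\psi$. Properties (1) to (3) hold for base paths running outside $H$, and the suitable paths inside $B_1$ and $B_2$. ∎

### 5.3. Proof of Proposition 5.1

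Let $\tilde L$ be the full preimage of $L$. The group $\pi_1(\tilde M\setminus\tilde L)$ is the kernel of $\pi_1(M\setminus L)\to\pi_1(M)$, so it contains all the $A_c$. By filling in the components which are not in $\hat L$, we regard $\psi$ as a homomorphism on this group.

The subgroup $A_c$ is generated by the meridians of the lifts of $c$. So $\psi(A_c)$ lies in $1+\mathfrak i_c$, where $\mathfrak i_c$ is the ideal generated by the variables of color $c$. Since $\mathfrak i_c^2=0$, the group $\psi(A_c)$ is abelian. Hence $\psi$ is well defined on the subgroup
$$\pi_1(\tilde M\setminus\tilde L)\Big/\prod_c[A_c,A_c]$$
of $G(L)$, and this subgroup contains $\gamma_n$.

We take the base paths of the $y_j$ as in Lemma 5.3(2). By Lemma 4.1, we may use any base paths for the loops $\ell_\varepsilon$. Since $A$ is abelian and is normalized by $1+Y_j$, the conjugation in Lemma 5.3(2) does not affect the commutators $[y_j,\ell_\varepsilon]$. As monomials with a repeated color vanish, we obtain
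$$\psi\big(\langle \ell_{\varepsilon_n},\ell_{\delta_0}\rangle\big)=1+\Big[[Y_2,\xi_{\delta_0}],\big[[Y_1,\xi_{\varepsilon_n}],Y_0\big]\Big].$$
The only term of this bracket on which $\varphi$ can be nonzero is $-Y_1\xi_{\varepsilon_n}Y_0Y_2\xi_{\delta_0}$. By (5.1) and Proposition 3.4(4), we get
$$\varphi(\psi(\gamma_n)-1)=\zeta(\varepsilon_1,\delta_0)-\zeta(\varepsilon_n,\delta_0)=1-\mathbf 1_{\mathcal H}(n).$$
So $\psi(\gamma_n)\ne1$ when $n\notin\mathcal H$. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.2.* Take $\mathcal H$ from Lemma 3.1, and $L$ and $K_n$ from §4.1, with the base paths of §5.3. These paths can be chosen in the lift of $W$, independently of $M$. Propositions 4.2 and 5.1 show that (1) and (2) are equivalent. Proposition 2.1 shows that (2) and (3) are equivalent. ∎

*Proof of Theorem 1.1.* Consider the prime decomposition of $M$. Either $\pi_1(M)$ is infinite cyclic or a nontrivial free product, or it is the group of an irreducible manifold. In the last case it is torsion-free, by the sphere theorem. So $\pi_1(M)$ always contains an element of infinite order.

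Embed $W$ along a knot representing this element. By Theorem 1.2, an algorithm as in the statement would decide membership in $\mathcal H$. ∎

*Proof of Corollary 1.3.* Let $\mathcal H'$ be the set of all $n$ such that some $\nu_j$ distinguishes $L\cup K_n$ from $L\sqcup O$. It is recursively enumerable, and it is disjoint from $\mathcal H$. Since $\mathcal H$ is recursively enumerable but not recursive, some integer $n$ lies in neither set. The links $L\cup K_n$ and $L\sqcup O$ are then as required. ∎

*Proof of Corollary 1.4.* Take for $M=W$ the exterior of an unknot $U\subset S^3$. The triviality of $K_n$ in the link group of $L$ in $W$ is preserved by isotopies of $U\cup L\cup K_n$, and by self-crossing changes of the components other than $U$. So by Theorem 1.2, the links $U\cup L\cup K_n$ and $(U\cup L)\sqcup O$ are equivalent if and only if $n\in\mathcal H$. ∎
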